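# Locally compact quantum groups deforming PGL(N,ℝ), PGL(n,ℍ) and the Lorentz groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $0<q<1$ we construct locally compact quantum groups, in the sense of Kustermans and Vaes, that deform the adjoint real groups with Lie algebras $\mathfrak{sl}(N,\mathbb R)$, $\mathfrak{sl}(n,\mathbb H)$ and $\mathfrak{so}(m,1)$, $m\neq3$. The quantized coordinate Hopf $*$-algebra is represented faithfully by affiliated operators, and the analytic coproduct extends the algebraic one. In particular we obtain a quantum de Sitter group $SO_q(4,1)$, and examples of every real rank.

## 1. Introduction

Noncompact real forms of Drinfeld–Jimbo quantum groups are easy to define as Hopf $*$-algebras. Realizing them as locally compact quantum groups [KV] is a long-standing problem. The best previous results are the following.

- Compact and complex semisimple groups are well understood [VY].
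- Woronowicz [W] showed that the coproduct of $SU_q(1,1)$ does not exist at the operator level. Following Korogodsky [Ko], Koelink and Kustermans [KK] constructed the quantum normalizer of $SU(1,1)$ in $SL(2,\mathbb C)$.
- De Commer [DC3] recovered that example from an action of $SU_q(2)$ on a type I factor. He proposed looking for higher-dimensional examples, and noted that the difficulty would lie in identifying the resulting quantum group.
- For $|q|=1$, the totally positive *semigroups* of split groups have been quantized in type A [DSSV]. The Borel parts, and hence their doubles, are now available in all classical types [DJM].
- For real $q$, [DC5] quantizes the group C\*-algebra of every real form. That construction gives coideals rather than quantum groups.

To my knowledge, for real $q$ no noncompact real form of a complex simple Lie algebra of rank at least two has been realized. Theorem 1 does this for three infinite families.

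A related rank-one phenomenon appears in Groenevelt [G]. For $U_q(\mathfrak{su}(1,1))$ the Casimir element is not essentially self-adjoint on $\pi^-\otimes\pi^+$. The correct object is an "indivisible" sum, in which two $q$-lattices are glued at the origin, and its structure is read off from the spectra of the Casimir and Cartan elements.

A similar picture holds for a compact quantum symmetric space. The values of the Casimir elements determine the spectral measure of a Cartan element, and show that the coaction lives on a glued sum of vacuum modules (§4). For our groups this sum can be assembled into a single type I factor (§5). De Commer's theorem then produces a quantum group. The main new step, in §6, solves the identification problem by a formula for the coordinate operators that uses no special functions.

The structure theory in §3 and §4.1 overlaps with [DM] and [DC4], where Cholesky factorizations and invariant states of twisted orbits are studied in general. We prove directly what we need.

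## 2. The theorem

### 2.1 Conventions

Let $\mathfrak g$ be complex simple, with simple roots $\alpha_i$, root lattice $Q$ and weight lattice $P$. We use the conventions of [DM] for $U=U_q(\mathfrak g)$:
$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad E_i^*=F_iK_i,\qquad K_i=K_{\alpha_i}.$$
Modules are finite-dimensional, unitary and of type 1. We write $1_\mu$ for the weight projections, and regard functions on weights as diagonal matrices. Inner products are linear on the right.

The R-matrix is $R=(\sum_{\beta\ge0}R_\beta)\,q^{-(\mathrm{wt},\mathrm{wt})}$, with $R_0=1$ and $R_\beta\in U^+_\beta\otimes U^-_{-\beta}$. It satisfies $R^*=R_{21}$.

Let $A$ be the Hopf $*$-algebra of matrix coefficients, with unitary matrices $u_V\in\operatorname{End}V\otimes A$. Then $Ru_1u_2=u_2u_1R$. The algebra $A$ is a domain [Jo]. Its Haar state $h$ is faithful on $A''\subset B(L^2)$. Let $A_0$ be spanned by the coefficients of modules with weights in $Q$.

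If $\xi,\eta$ have weights $\mu,\nu$, we say that $\langle\xi,u_V\eta\rangle$ has *biweight* $(\mu,\nu)$ and *degree* $-\mu$. Put $b\triangleleft X=(X\otimes\mathrm{id})\Delta b$. Thus $b\triangleleft K_\mu=q^{-(\mu,\beta)}b$ when $b$ has degree $\beta$.

### 2.2 Real forms

A real form $\mathfrak g_0$ is described by a Vogan diagram $(\tau,\epsilon)$. Here $\tau$ is a diagram automorphism with $\tau^2=1$, and $\epsilon:Q\to\{\pm1\}$ is a character equal to $1$ on the simple roots moved by $\tau$. We treat these cases:

| $\mathfrak g_0$ | type | $\tau$ | simple roots with $\epsilon=-1$ |
|---|---|---|---|
| $\mathfrak{sl}(N,\mathbb R)$, $N\ge3$ | $A_{N-1}$ | flip | the middle one, if $N$ is even |
| $\mathfrak{sl}(n,\mathbb H)$, $n\ge2$ | $A_{2n-1}$ | flip | none |
| $\mathfrak{so}(2n,1)$, $n\ge1$ | $B_n$ | identity | $\alpha_n$ |
| $\mathfrak{so}(2n+1,1)$, $n\ge2$ | $D_{n+1}$ | flip | none |

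Let $Q^\tau$ be the fixed lattice and put $Q^-=(1-\tau)Q$. Define a projection $p:Q\to Q^-$ by $p\alpha_i=\alpha_i-\alpha_{\tau i}$ if $i<\tau i$, and $p\alpha_i=0$ otherwise. Then $\tau p=-p$ and $p\tau=p-1+\tau$. Put
$$\omega(\mu,\nu)=\tfrac12\big((p\mu,\nu)-(\mu,p\nu)\big),\qquad\text{so that}\quad\omega(\tau\mu,\tau\nu)=-\omega(\mu,\nu).$$

Write $V^\tau$ for $V$ with the action twisted by $\tau$, and let $\tau$ act on $A$ by $u_V\mapsto u_{V^\tau}$. Define $\mathcal O$ to be the coalgebra $A_0$ with
$$x\circ x'=q^{\omega(\nu,\nu')-\omega(\mu,\mu')}xx',\qquad x^\dagger=\epsilon(\mu+\nu)\,\tau(x)^*,$$
for $x,x'$ of biweights $(\mu,\nu)$ and $(\mu',\nu')$. This is a Hopf $*$-algebra with the same antipode as $A_0$. Writing $T_V$ for $u_V$ viewed over $\mathcal O$, and $\Phi=q^{\omega(\mathrm{wt},\mathrm{wt})}$, we have
$$T_{V,1}T_{W,2}=\Phi^{-1}T_{V\otimes W}\Phi,\qquad T_{V^\tau}^\dagger=\epsilon\,T_V^{-1}\epsilon.\tag{1}$$

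At $q=1$, $\mathcal O$ is the coordinate $*$-algebra of the adjoint real algebraic group with Lie algebra $\mathfrak g_0$. For $\mathfrak{so}(2n,1)$ we have $\omega=0$, and $\mathcal O$ is the standard $\mathcal O_q(SO(2n,1))$. In the other cases it is the standard deformation with a Cartan twist.

Put $\mathbb T=\operatorname{Hom}(Q,S^1)$ and $\mathbb T^\tau=\{t:t|_{Q^-}=1\}$. The group $C=\mathbb T^\tau\times Q^-$ plays the role of the fundamental Cartan subgroup, with its split part discretized.

**Theorem 1.** *Let $0<q<1$ and let $\mathfrak g_0$ be in the table. There exist a locally compact quantum group $(\mathsf M,\Delta)$, with $\mathsf M\subset B(\mathcal K)$, and a faithful unital $*$-representation $\pi$ of $\mathcal O$ on a dense subspace $\mathcal D\subset\mathcal K$, with the following properties. Write $\Pi(x)=\pi(x^\dagger)^*$, a closed extension of $\pi(x)$.*

1. *Each $\Pi(x)$ is affiliated with $\mathsf M$, and $\Delta(\Pi(x))$ extends the operator $(\pi\otimes\pi)\Delta(x)$ on $\mathcal D\odot\mathcal D$.*
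2. *The $\Pi(x)$ generate $\mathsf M$ as a quantum group: no proper Baaj–Vaes subalgebra has all of them affiliated with it.*
3. *There is a continuous unitary representation $\mathsf m$ of $C$ preserving $\mathcal D$, with $\mathsf m_{(t,\gamma)}\pi(T_V)\mathsf m_{(t,\gamma)}^*=t^{-1}K_\gamma\,\pi(T_V)$. The maps $\ell_c=\operatorname{Ad}\mathsf m_c$ preserve $\mathsf M$ and are left translations: $\Delta\ell_c=(\ell_c\otimes\mathrm{id})\Delta$.*
4. *The quantum group is neither compact nor discrete.*

A *Baaj–Vaes subalgebra* is a von Neumann subalgebra $\mathsf N$ with $\Delta\mathsf N\subset\mathsf N\bar\otimes\mathsf N$ that is invariant under the unitary antipode and the scaling group. It is again a locally compact quantum group [BV, Prop. A.5].

Other real forms, such as $\mathfrak{su}(2,1)$, are not covered. We do not compute the Haar weights explicitly.

### 2.3 Quoted results

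**(A) K-matrices** ([BK], [DM, §4]). Let $X$ be the set of black nodes of the Satake diagram of $\mathfrak g_0$, and let $\Theta$ be the associated involution of $P$. There is an invertible $k\in\prod_\lambda\operatorname{End}V_\lambda$ with
$$\Delta(k)=R_{21}\,k_2\,(R^\tau_{21})^{-1}k_1,\qquad k^*=z\,\tau(k).\tag{2}$$
Here $R^\tau=(\tau\otimes\mathrm{id})R$, and $z$ is a character of $P/Q$. Moreover:

- (a) $xk=k\tau(x)$ for $x\in U_q(\mathfrak g_X)$;
- (b) $k$ maps weight $\nu$ into weights in $\Theta\tau\nu+(1-\Theta)Q$.

To obtain this form from the $*$-compatible matrix of [DM], remove its central sign factor, apply the unitary antipode and invert. Property (b) comes from the factorization in [BK] into a quasi-K-matrix, a Cartan factor and the Lusztig operators of $w_X$ and $w_0$. For the parameters $\mathbf s=0$ used here, the quasi-K-matrix has weights in $(1-\Theta)Q$; see [DK].

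**(B) Reflection** ([DC1], [DC2, Props. 3.6, 3.7]). Let $\mathbb M\subset B(\mathcal L)$ be a locally compact quantum group, and let $\delta:B(\mathcal H)\to\mathbb M\bar\otimes B(\mathcal H)$ be a coaction. Choose a unitary $\mathcal G:\mathcal L\otimes\mathcal H\to\mathcal K\otimes\mathcal H$ with $\delta(\phi)=\mathcal G^*(1\otimes\phi)\mathcal G$. Let $\mathcal N\subset B(\mathcal K\oplus\mathcal L)$ be the von Neumann algebra generated by $\mathbb M$ and the matrix entries of $\mathcal G$.

Then $\Delta$ extends to a normal $*$-homomorphism $\mathcal N\to\mathcal N\bar\otimes\mathcal N$ with $(\Delta\otimes\mathrm{id})\mathcal G=\mathcal G_{13}\mathcal G_{23}$. It makes the corner $\mathsf P=1_{\mathcal K}\mathcal N1_{\mathcal K}$ a locally compact quantum group.

**(C) Twining characters** [J]. Let $\lambda=\tau\lambda$ be dominant. Let $s$ be the involution of $V_\lambda$ that implements $\tau$ and fixes the highest weight vector. For a character $t$ of $P^\tau$,
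$$\sum_{\mu=\tau\mu}\operatorname{Tr}(s1_\mu)\,t(\mu)=\frac{\sum_{w\in W^\tau}\pm\, t(w(\lambda+\rho))}{\sum_{w\in W^\tau}\pm\, t(w\rho)},$$
with signs independent of $\lambda$. The integers $\operatorname{Tr}(s1_\mu)$ do not depend on $q$, since $s$ is an involution of Lusztig's integral form.

**(D)** [L, §23.3]. In a tensor product of two irreducible modules, the product of a highest and a lowest weight vector is cyclic. Every weight vector of every module is the image of such a vector under a module map.

## 3. The symmetric space and its Cholesky factorization

Put $Z_V=u_Vk_Vu_{V^\tau}^*$. Let $B\subset A$ be the span of the entries of all $Z_V$. Define $B_0$ in the same way using modules with weights in $Q$. Both spaces are stable under $\triangleleft$. With superscripts denoting the legs of $A\otimes A$,
$$\Delta(Z_V)=u_V^{(1)}Z_V^{(2)}u_{V^\tau}^{(1)*},\qquad Z_V^*=zZ_{V^\tau}.\tag{3}$$

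Define algebra homomorphisms $\Lambda_V^\pm:A\to\operatorname{End}V\otimes A$ by
$$\Lambda_V^+(u_W)=R_{21}u_{W,2},\qquad\Lambda_V^-(u_W)=R_{12}^{-1}u_{W,2}.$$
Then $\Lambda_V^-(b)=\Lambda_V^+(b^*)^*$. If $b$ has degree $\beta$, the matrix $\Lambda_V^+(b)$ is triangular. Its diagonal entries are $q^{(\mu,\beta)}b$, and its other entries lower the weight in $V$.

The relation $R_{21}u_2u_1=u_1u_2R_{21}$ gives
$$\Delta(\Lambda_V^+(b))=u_V^{(1)}\,(\mathrm{id}\otimes\Lambda_V^+)(\Delta b)\,u_V^{(1)*}.\tag{4}$$
The same relation carries (2) over to $Z$, so that $Z_{V\otimes W}=R_{21}Z_2(R_{21}^\tau)^{-1}Z_1$. Flipping the factors and conjugating by $R$ gives $Z_{V\otimes W}=Z_1(R^\tau)^{-1}Z_2R$. In other words,
$$Z_{V\otimes W}=\Lambda_V^+(Z_W)Z_V=Z_V\Lambda_{V^\tau}^-(Z_W).\tag{5}$$
The partial transpose of $(R^\tau)^{-1}$ is triangular and invertible. Hence products of entries of $Z_V$ and $Z_W$ lie in the span of the entries of $Z_{V\otimes W}$. So $B$ and $B_0$ are $*$-algebras, and
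$$\Lambda_V^+(b)Z_V=Z_V\Lambda_{V^\tau}^-(b)\qquad(b\in B).\tag{6}$$

For dominant $\lambda$, with unit highest weight vector $\xi_\lambda$, put
$$d_\lambda=\langle\xi_\lambda,Z_{V_\lambda}\xi_\lambda\rangle,\qquad a_\lambda=q^{(\lambda,\lambda-\tau\lambda)/2}d_\lambda.$$
These elements have degree $\tau\lambda-\lambda$. They are nonzero by the cyclicity in (D), since $k_{V_\lambda}\ne0$. The highest corners of (3), (5) and (6) give
$$a_\lambda^*=z(\lambda)a_{\tau\lambda},\qquad a_\lambda a_{\lambda'}=a_{\lambda+\lambda'},\qquad a_\lambda b=q^{(\lambda+\tau\lambda,\beta)}\,b\,a_\lambda\tag{7}$$
for $b\in B$ of degree $\beta$.

Put $\lambda_0=2|P/Q|\rho$ and $a=a_{\lambda_0}\in B_0$. Then $a=(a_\rho^*a_\rho)^{|P/Q|}$ is positive and has degree zero. In $\tilde B=B[a^{-1}]$ all $a_\lambda$ are invertible. So $a_\mu$ is defined, and satisfies (7), for all $\mu\in P$. Put $d_\mu=q^{-(\mu,\mu-\tau\mu)/2}a_\mu$.

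**Lemma 2.** *Let $c$ have degree zero in a $\triangleleft$-stable subalgebra of $A$, and suppose $cb=\sigma(b)c$ there. Let $E$ be $E_i$ or $F_iK_i$, and suppose $\sigma(b\triangleleft E)=r\,\sigma(b)\triangleleft E$. Then*
$$(1-r^{-1})\,c\,(b\triangleleft E)=\sigma(b\triangleleft K_i)(c\triangleleft E)-(c\triangleleft E)\,b.$$

*Proof.* Apply $\triangleleft E$ to $cb=\sigma(b)c$, using $\Delta E=E\otimes1+K_i\otimes E$. Then substitute $(\sigma(b)\triangleleft E)c=r^{-1}c\,(b\triangleleft E)$. ∎

Take $c=a$ and $r_i=q^{2(\lambda_0,\alpha_i)}\neq1$. The elements $e_i=(1-r_i^{-1})^{-1}a^{-1}(a\triangleleft E_i)\in B_0[a^{-1}]$ have degree $\alpha_i$ and satisfy
$$b\triangleleft E_i=(b\triangleleft K_i)e_i-e_ib\qquad(b\in B).\tag{8}$$
Let $\mathcal E$ be the unital algebra they generate. Let $\hat B$ be obtained from $\tilde B$ by adjoining self-adjoint elements $K_\mu$, as a crossed product by $P$, with $K_\mu bK_\mu^{-1}=q^{(\mu,\beta)}b$. Put $\mathbf K_V=\sum_\mu1_\mu\otimes K_\mu$.

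**Proposition 3.** *There are unipotent, weight-lowering matrices $N_V\in\operatorname{End}V\otimes\mathcal E$, natural in $V$, whose entries from weight $\mu$ to weight $\mu-\beta$ have degree $\beta$. With $L_V=N_V\mathbf K_V$ they satisfy*
$$\Lambda_V^+(b)=L_VbL_V^{-1},\qquad L_{V\otimes W}=L_{V,1}L_{W,2},\qquad Z_V=N_V\Big(\sum_\mu1_\mu\otimes d_\mu\Big)N_{V^\tau}^*.$$

*Proof.* Put $\iota(K_\mu)=K_\mu$ and $\iota(E_i)=K_ie_i$. This defines a homomorphism into $\hat B$ from the Borel algebra without Serre relations. By (8),
$$b\triangleleft X=\iota(SX_{(1)})\,b\,\iota(X_{(2)})\qquad(b\in B).$$

A Serre element $X$ of weight $\beta$ satisfies $\Delta X=X\otimes1+K_\beta\otimes X$ and $a\triangleleft X=0$. So $a$ commutes with $K_{-\beta}\iota(X)\in\tilde B$. This element has degree $\beta$, and $(\lambda_0,\beta)>0$, so it vanishes by (7). Thus $\iota$ is defined on $U_q(\mathfrak b^+)$.

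Let $L_V$ be $R^{-1}$ with $\iota$ applied to the first leg and the second leg acting on $V$. The first two identities follow from $(\Delta\otimes\mathrm{id})R=R_{13}R_{23}$, $(S\otimes\mathrm{id})R=R^{-1}$ and $(\mathrm{id}\otimes\Delta)R=R_{13}R_{12}$. The form of $R$ gives the factorization $L_V=N_V\mathbf K_V$.

Put
$$D_V=N_V^{-1}Z_V(N_{V^\tau}^*)^{-1},\qquad C_V=L_V^{-1}Z_V(L_{V^\tau}^*)^{-1}=\mathbf K_V^{-1}D_V\mathbf K_{V^\tau}^{-1}.$$
By (6), the entries of $C_V$ commute with $\tilde B$. Hence the entries of $D_V$ commute with $a$. The entry from weight $\nu$ to weight $\mu$ has degree $\tau\nu-\mu$, so it vanishes unless $(\rho,\mu)=(\rho,\nu)$. In particular, highest and lowest weight vectors $v$ of irreducible modules are eigenvectors, in the sense that $D_Vv=v\otimes d$ with $d\in\tilde B$.

By (5), and because the entries of $C_V$ and $N_{W^\tau}^*$ commute,
$$C_{V\otimes W}=C_{W,2}\,\mathbf K_{W^\tau,2}\,C_{V,1}\,\mathbf K_{W^\tau,2}^{-1}.$$
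So if $v,v'$ are eigenvectors of weights $\mu,\nu$ with eigenvalues $d,d'$, then $v\otimes v'$ has eigenvalue $q^{(\mu,\tau\nu-\nu)}d'd$.

By (D) and naturality, every weight vector is an eigenvector. Passing to direct sums shows that the eigenvalue depends only on the weight. It equals $d_\lambda$ for dominant $\lambda$, and so equals $d_\mu$ for every $\mu$ by the product rule. ∎

## 4. The glued sum

### 4.1 There is no mass at the origin

By (7), $\tilde B$ has a $*$-representation on $L^2_+=\bigcup_{r>0}1_{[r,\infty)}(a)L^2$. Define the *vacuum space*
$$\mathcal V=\{\zeta\in L^2_+:e_i^*\zeta=0\text{ for all }i\}.$$
Each $e_i^*$ multiplies the spectral support for $a$ by $r_i^{-1}>1$, and $a$ is bounded. So every nonzero vector of $L^2_+$ is sent to a nonzero vacuum vector by some monomial in the $e_i^*$.

On the closed subspace $\mathcal V\cap1_{[r,\infty)}(a)L^2$ the $a_\mu$ act as commuting, bounded, invertible normal operators. We call a point $\chi:P\to\mathbb C^\times$ of their joint spectrum, for some $r$, a *vacuum character*. Vacuum characters exist because $a\neq0$. Compressing to this subspace and using Proposition 3, we get a state $\psi_\chi$ on $B$ with
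$$(\mathrm{id}\otimes\psi_\chi)Z_V=D_V(\chi):=\sum_\mu q^{-(\mu,\mu-\tau\mu)/2}\chi(\mu)\,1_\mu.\tag{9}$$

**Proposition 4.** *The operator $a$ is injective on $L^2$.*

*Proof.* Let $\lambda=\tau\lambda$ be dominant and $V=V_\lambda$. Then $Z_Vs=u_V(k_Vs)u_V^*$. Hence the Casimir element $(\operatorname{Tr}\otimes\mathrm{id})(K_{-2\rho}Z_Vs)$ is a scalar. By Schur's lemma $(\mathrm{id}\otimes h)(Z_Vs)$ is scalar too, and its corner entry is $h(a_\lambda)$. Evaluating the Casimir element in both $h$ and $\psi_\chi$ gives
$$h(a_\lambda)\dim_qV_\lambda=\sum_{\mu=\tau\mu}\operatorname{Tr}(s1_\mu)\,t(\mu),\qquad t(\mu)=\chi(\mu)q^{-2(\rho,\mu)}.$$

Take $\lambda=j\lambda_0$ with $j\ge0$. By (C), the right side satisfies the linear recurrence in $j$ with characteristic roots $t(w\lambda_0)$, $w\in W^\tau$. This is clear for generic $t$, and holds for all $t$ by continuity.

These roots are positive. Indeed $\overline{\chi(w\rho)}=z(w\rho)\chi(w\rho)$, so $\chi(w\rho)^{2|P/Q|}>0$. The right side is therefore a finite sum $\sum_lp_l(j)c_l^{\,j}$, with polynomials $p_l$ and $c_l>0$, for all $j\geq 0$ including $j=0$.

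Weyl's product formula extends $1/\dim_qV_{j\lambda_0}$ to a bounded holomorphic function on $\operatorname{Re}j\ge0$. We obtain a holomorphic function $F$ on this half-plane with $F(j)=h(a^j)$ for integers $j\ge0$. It has exponential type and grows at most polynomially on vertical lines.

By Carlson's theorem, $F(x)=h(a^x)$ for all $x>0$. Letting $x\downarrow0$ gives $h(1_{(0,\infty)}(a))=F(0)=1$. Since $h$ is faithful, $a$ is injective. ∎

### 4.2 Which vacuum characters occur

**Proposition 5.** *All vacuum characters have the same restriction to $Q^\tau$. If $\tau i=i$, then $\chi(\alpha_i)$ is real with sign $\epsilon(\alpha_i)$.*

*Proof.* Make $\operatorname{End}V\cong V\otimes(V^\tau)^*$ a module by $X\cdot y=X_{(1)}y\,\tau(SX_{(2)})$. Let $\mathcal M_V$ be the submodule generated by $k_V$. Since $(\mathrm{id}\otimes X)Z_V=X\cdot k_V$, we have $Z_V\in\mathcal M_V\otimes B$. By (9), $D_V(\chi)\in\mathcal M_V$.

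The projection $1_\mu$ has weight $\mu-\tau\mu$ in this module. If $\tau i=i$, then $E_i\cdot D_V(\chi)=[E_i,D_V(\chi)]$. So if this vanishes and $E_i\ne0$ on $V$, then $\chi(\alpha_i)=1$. Write $\mathsf e_j$ for the usual coordinate weights.

*Type A.* Take $V=\mathbb C^N$, where $N=2n$ in the quaternionic case, and put $j'=N+1-j$. Then $\tau\mathsf e_j=-\mathsf e_{j'}$ and $\operatorname{End}V\cong S^2V\oplus\wedge^2V$.

- For $\mathfrak{sl}(N,\mathbb R)$ we have $\Theta=-1$. By (b) the weights of $k_V$ lie in $2P$, so they have the form $2\mathsf e_j$. Thus $\mathcal M_V=S^2V$.
- For $\mathfrak{sl}(n,\mathbb H)$ we have $X=\{1,3,\dots,2n-1\}$. By (a), $k_V$ is a combination of the singlets for these $n$ copies of $U_q(\mathfrak{sl}_2)$. Thus $\mathcal M_V=\wedge^2V$.

In both cases the weight spaces of $\mathcal M_V$ are lines. For $j\neq j'$, the component of $D_V(\chi)$ of weight $\mathsf e_j+\mathsf e_{j'}$ is proportional to $\chi(\mathsf e_j)1_{\mathsf e_j}+\chi(\mathsf e_{j'})1_{\mathsf e_{j'}}$. So $\chi(\mathsf e_j-\mathsf e_{j'})$ is determined, and these roots span $Q^\tau$.

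If $N=2n$, the only fixed node is $n$. In $\wedge^2V$, the element $E_n$ kills all the weight spaces $\mathsf e_j+\mathsf e_{j'}$, so $\chi(\alpha_n)=1$. In $S^2V$, the component with $j=n$ belongs to the triplet of the $n$-th $U_q(\mathfrak{sl}_2)$. Its quantum trace on the corresponding doublet is therefore zero, which forces $\chi(\alpha_n)<0$.

*Types B and D.* Take $V$ to be a spin or half-spin module. Here $\Theta$ is the reflection in $\mathsf e_1$, and $X$ consists of all nodes except the first. By (b), the weights of $k_V$ are odd multiples of $\mathsf e_1$, hence equal to $\pm\mathsf e_1$.

The subspaces of $V$ with first weight coordinate $\pm\frac12$ are irreducible under $U_q(\mathfrak g_X)$. By Schur's lemma, the $U_q(\mathfrak g_X)$-fixed vectors of each weight $\pm\mathsf e_1$ in $\operatorname{End}V$ form at most a line. The copy of the vector module in $\operatorname{End}V$ contains such vectors. By (a), $\mathcal M_V$ is that copy.

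In type $D_{n+1}$, the components of $D_V(\chi)$ have weights $\pm\mathsf e_{n+1}$, and each lies in a fixed line. This determines $\chi(\mu-\mu')$ whenever $\mu,\mu'$ are weights of $V$ with the same last coordinate. These differences span $Q^\tau$. For $i<n$, the element $E_i$ kills both components, so $\chi(\alpha_i)=1$.

In type $B_n$, $D_V(\chi)$ lies in the zero-weight line of the vector module. This determines $\chi|_Q$ and gives $\chi(\alpha_i)=1$ for $i<n$. The quantum trace vanishes on $\mathcal M_V$, so
$$\prod_{j=1}^n\big(1+\chi(\alpha_n)q^{-2(\rho,\mathsf e_j)}\big)=0.$$
Hence $\chi(\alpha_n)<0$. ∎

In type $B_n$ a gluing like that of [G] is directly visible. For the spin weight $\lambda$, the value $\chi(\lambda)$ is determined up to sign, and $h(a_\lambda)=0$ forces both signs to occur. So the spectrum of $a_\lambda$ consists of two opposite $q$-lattices meeting at the origin.

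## 5. A coaction on a type I factor

From now on all modules have weights in $Q$. Fix a vacuum character $\chi$ and put $\mathcal B=B_0''$.

### 5.1 The factor

By Proposition 5, $a_\mu$ acts on $\mathcal V$ as the scalar $\chi(\mu)$ for $\mu\in Q^\tau$. So $\mathcal E\mathcal V$ is spanned by eigenvectors of $a$, with eigenvalues $\chi(\lambda_0)q^{2(\lambda_0,\beta)}$ for $\beta\ge0$.

This span is dense in $L^2$. Otherwise, by Proposition 4, its orthogonal complement would contain a nonzero vector of $L^2_+$. Applying a monomial in the $e_i^*$ would then give a nonzero vacuum vector orthogonal to $\mathcal V$.

Consequently the nonzero spectrum of $a$ is discrete, and $\mathcal V$ is its top eigenspace. The projection $f$ onto $\mathcal V$ lies in $\mathcal B$ and has central support $1$.

For $\mu\in Q$, the phase of $\chi(\mu)^{-1}a_\mu$ is a unitary in $\mathcal B$, and it is central by (7). It is multiplicative in $\mu$ and trivial for $\mu\in Q^\tau$. We may therefore denote it by $v_{\tau\mu-\mu}$. This gives a group of central unitaries $v_\gamma$ of degree $\gamma\in Q^-$, with $a_\mu f=\chi(\mu)v_{\tau\mu-\mu}f$. By Proposition 3,
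$$fB_0f=\operatorname{span}\{v_\gamma f:\gamma\in Q^-\}.\tag{10}$$

Let $(\mathcal H,\Omega)$ be the GNS space of $\mathcal B$ for the state $h(f\cdot f)/h(f)$. By Proposition 3,
$$\mathcal H_0:=B_0\Omega=\operatorname{span}\{\mathcal Ev_\gamma\Omega:\gamma\in Q^-\}.$$
This space is orthogonally graded by degree. Each graded piece is finite-dimensional, because $(\rho,Q^-)=0$. Let $K_\mu$ act in degree $\beta$ by $q^{(\mu,\beta)}$, and let $\mathsf w_t$, for $t\in\mathbb T$, act there by $t(\beta)$. On $\mathcal H_0$ we have
$$a_\mu=\chi(\mu)K_{\mu+\tau\mu}v_{\tau\mu-\mu}\qquad(\mu\in Q).\tag{11}$$

Put $\mathbb T'=\{t\in\mathbb T:t=t\circ p\}$. It is the dual group of $Q^-$.

**Lemma 6.** *The covariant representation on $\mathcal H$ identifies $\mathcal B\rtimes\mathbb T'$ with $B(\mathcal H)$.*

*Proof.* In the crossed product put $f_1=f\int_{\mathbb T'}\mathsf w_t\,dt$. By (10), this projection is minimal. It has central support $1$, since $\sum_\gamma v_\gamma f_1v_\gamma^*=f$. So the crossed product is a type I factor. The normal pure state defined by $f_1$ agrees with the vector state of $\Omega$ on the elements $b\mathsf w_t$, and $\Omega$ is cyclic. ∎

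The torus $\mathbb T'$ acts on $A_0''$ by the quantum group automorphisms $u_V\mapsto t^{-1}u_Vt$. Put $\mathbb M=A_0''\rtimes\mathbb T'$, with canonical unitaries $\hat{\mathsf w}_t$, and set $\Delta\hat{\mathsf w}_t=\hat{\mathsf w}_t\otimes\hat{\mathsf w}_t$. This is a locally compact quantum group, namely a bicrossed product with one trivial action [VV].

By (3), $\Delta:\mathcal B\to A_0''\bar\otimes\mathcal B$ is equivariant for the diagonal action of $\mathbb T'$. It therefore extends to a coaction
$$\delta:B(\mathcal H)\to\mathbb M\bar\otimes B(\mathcal H),\qquad\delta|_{\mathcal B}=\Delta,\quad\delta(\mathsf w_t)=\hat{\mathsf w}_t\otimes\mathsf w_t.$$
Represent $\mathbb M$ in standard form on $\mathcal L$. Now (B) provides $\mathcal G$, $\mathcal K$, $\mathcal N$ and a locally compact quantum group $\mathsf P$.

### 5.2 A square root of $Z$

We have $\overline{\chi(\mu)}=\chi(\tau\mu)$ on $Q$. By Proposition 5 we can therefore choose, on simple roots, a character $\kappa$ of $Q$ with $\chi(\mu)=\epsilon(\mu)\kappa(\mu)\overline{\kappa(\tau\mu)}$. Define operators on $\mathcal H_0$ and $V\otimes\mathcal H_0$ by
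$$y_\mu=\kappa(\mu)\,q^{(\mu,p\mu)/2}K_\mu v_{-p\mu},\qquad Y_V=N_V\sum_\mu1_\mu\otimes y_\mu.$$

We have $v_\gamma K_\mu=q^{-(\mu,\gamma)}K_\mu v_\gamma$ and $(\mu,p\mu)+(\tau\mu,p\tau\mu)=(\mu,\mu-\tau\mu)$. Together with (11), these give
$$y_\mu y_\nu=q^{\omega(\mu,\nu)}y_{\mu+\nu},\qquad\epsilon(\mu)\,y_\mu y_{\tau\mu}^*=d_\mu.$$
The $v_\gamma$ commute with $B_0[a^{-1}]$. So Proposition 3 yields
$$Y_{V,1}Y_{W,2}=Y_{V\otimes W}\Phi,\qquad Z_V=Y_V\,\epsilon\,Y_{V^\tau}^*,\tag{12}$$
$$Y_VbY_V^{-1}=\Lambda_V^+(b),\qquad Y_V\mathsf w_tY_V^{-1}=t\otimes\mathsf w_t\qquad(b\in B_0,\ t\in\mathbb T').\tag{13}$$

Fix a homogeneous orthonormal basis of $\mathcal H_0$. In it, the matrices $Y_V^{\pm1}$ have finitely many nonzero entries in each row and column.

**Lemma 7.** *Let $\phi\in B(\mathcal H)$ have finitely many nonzero entries. Write $u=u_V$ and $Y=Y_V$. For $\psi,\psi'\in V\otimes\mathcal L\odot\mathcal H_0$,*
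$$\langle\psi,\;u^*\delta(Y\phi Y^{-1})u\,\psi'\rangle=\langle Y^*\psi,\;\delta(\phi)\,Y^{-1}\psi'\rangle.$$

*Proof.* First take $\phi=b\mathsf w_t$, with $b\in B_0$ homogeneous and $t\in\mathbb T'$. The identity follows from (4) and (13), since $t\otimes\hat{\mathsf w}_t$ commutes with $u$.

Next let $\varphi$ be the indicator function of a positive number. Choose polynomials $g_j$ converging uniformly to $x^{-2m}\varphi(x)$ on the spectrum of $a$. Then $b_j=ba^mg_j(a)a^m$ converges to $b\varphi(a)$ in norm. For large $m$, the two factors $a^m$ absorb the denominators in $N_V^{\pm1}$. So $Yb_jY^{-1}$ converges to $Yb\varphi(a)Y^{-1}$ in norm as well. The identity therefore holds for $\phi=b\varphi(a)\mathsf w_t$.

Finally, for homogeneous $b,b'\in B_0$, with $b'$ of degree $\beta'$,
$$|b\Omega\rangle\langle b'\Omega|=bf_1b'^*=\int_{\mathbb T'}t(\beta')^{-1}\,bb'^*\varphi(a)\,\mathsf w_t\,dt$$
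for a suitable $\varphi$. Since $\delta$ is normal, we may integrate the identity. These rank-one operators span the finite matrices. ∎

## 6. Proof of Theorem 1

The coordinate operators are defined by the formula
$$\boxed{\;T_V\,\mathcal G=Y_V^{-1}\,\mathcal G\,u_V\,Y_V\;}\tag{14}$$
read entry by entry. Each entry of the right side is a finite linear combination of operators $\mathcal G_{jl}u_{rs}\in\mathcal N$.

### Step 1. Formula (14) defines a $*$-representation

Let $\mathfrak D$ be the space of formal finite sums $\sum\mathcal G_{jl}\eta_{jl}$ with $\eta_{jl}\in\mathcal L$. Its image $\mathcal D$ in $\mathcal K$ is dense, because $\mathcal G$ is unitary. Give $\mathfrak D$ the semidefinite form pulled back from $\mathcal K$.

Formula (14) is natural in $V$, so it defines a linear map $\mathcal O\to\operatorname{End}\mathfrak D$. By (12),
$$T_1T_2\,\mathcal G=(Y_1Y_2)^{-1}\mathcal G\,u_1u_2\,Y_1Y_2=\Phi^{-1}T_{V\otimes W}\Phi\,\mathcal G.$$
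By (1), the map is a unital algebra homomorphism.

To check adjoints, let primes on $T,u,Y$ refer to $V^\tau$. Consider the vectors
$$\zeta=\langle\xi|\,\mathcal G\psi,\qquad\tilde\zeta=\langle\tilde\xi|\,Y^{-1}\mathcal G\tilde\psi,$$
where $\xi,\tilde\xi\in\mathcal H_0$ and $\psi,\tilde\psi\in V\otimes\mathcal L\odot\mathcal H_0$. Vectors of either kind span $V\otimes\mathfrak D$. For the second kind this holds because $Y^{-1}$ is triangular with invertible diagonal.

By (14), $T^{-1}\tilde\zeta=\langle\tilde\xi|\,\mathcal GY^{-1}u^*\tilde\psi$. Put $\phi=|\xi\rangle\langle\tilde\xi|$. By (12), $(Y'^*)^{-1}\epsilon=Z^{-1}Y$ and $(Z^*)^{-1}Y'=(Y^*)^{-1}\epsilon$. The operator $Z$ is bounded with bounded inverse, and (3) gives $\delta(Z^{-1})=u'Z^{-1}u^*$. Therefore
$$\begin{aligned}
\langle T'\zeta,\epsilon\tilde\zeta\rangle
&=\langle u'Y'\psi,\;\delta\big((Y'^*)^{-1}\epsilon\,\phi\,Y^{-1}\big)\tilde\psi\rangle\\
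&=\langle Y'\psi,\;Z^{-1}u^*\,\delta(Y\phi Y^{-1})\,\tilde\psi\rangle\\
&=\langle(Y^*)^{-1}\epsilon\psi,\;u^*\delta(Y\phi Y^{-1})u\;u^*\tilde\psi\rangle\\
&=\langle\epsilon\psi,\;\delta(\phi)\,Y^{-1}u^*\tilde\psi\rangle\\
&=\langle\zeta,\epsilon T^{-1}\tilde\zeta\rangle.
\end{aligned}$$
The fourth equality is Lemma 7.

By (1), this says that $x^\dagger$ is a formal adjoint of $x$ for every $x\in\mathcal O$. In particular null vectors are preserved. So (14) defines a $*$-representation $\pi$ on $\mathcal D$.

### Step 2. Affiliation

For an entry $g$ of $\mathcal G$, the operator $\pi(x)g$ is bounded and belongs to $\mathcal N$. The graph of the closure $\bar\pi(x)$ is the closed span of the ranges of the columns $\binom{g}{\pi(x)g}$. Their range projections lie in $M_2(\mathsf P)$. Hence $\bar\pi(x)$ and its adjoint are affiliated with $\mathsf P$.

A normal homomorphism preserves range projections and suprema. So the graph of $\Delta(\bar\pi(x))$ is the closed span of the ranges of the columns
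$$\binom{\Delta(g)}{\Delta(\pi(x)g)}.\tag{15}$$

### Step 3. Translations

For $t\in\mathbb T$ and $\gamma\in Q^-$, define automorphisms of $\mathbb M$ by
$$\ell_t(u_V)=t^{-1}u_V,\quad\ell_t(\hat{\mathsf w}_s)=\hat{\mathsf w}_s,\qquad\ell_\gamma(u_V)=u_V,\quad\ell_\gamma(\hat{\mathsf w}_s)=s(\gamma)^{-1}\hat{\mathsf w}_s.$$
Let $(\ell,\mathsf w)$ be either $(\ell_t,\mathsf w_t)$ or $(\ell_\gamma,v_\gamma)$, and let $\mathsf l$ be the standard implementation of $\ell$ on $\mathcal L$.

On generators one sees that $\delta\circ\operatorname{Ad}\mathsf w=(\ell\otimes\mathrm{id})\delta$. Hence $(1\otimes\mathsf w^*)\mathcal G(\mathsf l\otimes1)\mathcal G^*$ commutes with $1\otimes B(\mathcal H)$. Write it as $\mathsf m\otimes1$. Then
$$\mathsf m\,\mathcal G\,\mathsf l^*=\mathsf w^*\mathcal G.\tag{16}$$
So $\mathsf m$ preserves $\mathcal D$, and $\operatorname{Ad}(\mathsf m\oplus\mathsf l)$ extends $\ell$ to $\mathcal N$. The identity $\Delta\ell=(\ell\otimes\mathrm{id})\Delta$ holds on $\mathbb M$ and on $\mathcal G$, hence on $\mathcal N$. The unitaries $\mathsf m$ form continuous representations of $\mathbb T$ and of $C$.

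From (14) and (16),
$$\mathsf mT_V\mathsf m^*\,\mathcal G=(\mathsf wY_V\mathsf w^*)^{-1}\,\mathcal G\,\ell(u_V)\,Y_V.$$
For $t\in\mathbb T^\tau$ we have $\mathsf w_tY_V\mathsf w_t^*=t^{-1}Y_Vt$. Also $v_\gamma Y_Vv_\gamma^*=Y_V(K_\gamma^{-1}\otimes1)$. Substituting gives the formula in assertion 3.

### Step 4. The coproduct

We claim that for $\zeta\in\mathcal D\odot\mathcal D$, $\psi\in\mathcal L\otimes\mathcal L$ and every entry $g$ of $\mathcal G$,
$$\langle(\pi\otimes\pi)(\Delta x^\dagger)\zeta,\;\Delta(g)\psi\rangle=\langle\zeta,\;\Delta(\pi(x)g)\psi\rangle.\tag{17}$$

We may take $\psi=\psi_1\otimes\psi_2$ and $\zeta=g_1\eta_1\otimes g_2\eta_2$, where $g_1,g_2$ are entries of $\mathcal G$. Both sides are continuous in $\psi_i$ and $\eta_i$. So we may assume that these are eigenvectors of the $\mathsf l_t$, $t\in\mathbb T$.

Define scalar matrices, indexed by the basis of $V\otimes\mathcal H$, by
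$$S_i=\langle g_i\eta_i,\;\mathcal G\,u_V\,\psi_i\rangle.$$
By (16), the vector $\mathcal G_{jl}u_{rs}\psi_i$ is an eigenvector of the $\mathsf m_t$. For fixed $r$, its weight is a constant minus the degree of the $j$-th basis vector. The vector $g_i\eta_i$ is also an eigenvector, and the graded pieces of $\mathcal H_0$ are finite-dimensional. So $S_i$ has only finitely many nonzero rows.

Let $x$ run over the entries of $T_V$, and $g$ over the entries of $\mathcal G$. Use $\Delta(\mathcal G_{jl})=\sum_m\mathcal G_{jm}\otimes\mathcal G_{ml}$ and Step 1. The left sides of (17) then form the matrix
$$(Y^{-1}S_1Y)(Y^{-1}S_2Y).$$
Applying $\Delta$ to (14) shows that the right sides form $Y^{-1}S_1S_2Y$. All these matrices are column-finite, so their multiplication is associative. This proves (17).

By (15) and (17),
$$(\pi\otimes\pi)(\Delta x^\dagger)\subset\Delta(\bar\pi(x))^*=\Delta(\Pi(x^\dagger)).$$

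### Step 5. Faithfulness

For dominant $\lambda\in Q$, let $c_\lambda$ be the coefficient of $u_{V_\lambda}$ at unit vectors of weights $(\lambda,w_0\lambda)$. By (14) and triangularity,
$$\pi(c_\lambda)\,\mathcal G=y_\lambda^{-1}\,\mathcal G\,c_\lambda\,y_{w_0\lambda}\ne0.\tag{18}$$
Put $b_\lambda=c_\lambda^*c_\lambda$. The extreme corner of $R_{21}u_2u_1=u_1u_2R_{21}$ gives
$$b_\lambda x=q^{-2(\lambda,\mu-w_0\nu)}\,x\,b_\lambda\tag{19}$$
for $x$ of biweight $(\mu,\nu)$. It also shows that the $c_\lambda$ and their adjoints commute, so $b_\lambda b_{\lambda'}=b_{\lambda+\lambda'}$. Since $b_\lambda$ has biweight zero, multiplication by it is the same in $\mathcal O$ and in $A_0$.

Suppose $I=\ker\pi\ne0$, and consider the ideal
$$I'=\{x\in\mathcal O:xb_\lambda\in I\text{ for some }\lambda\}.$$
The characters $t^{-1}K_\gamma$, $(t,\gamma)\in C$, separate the points of $Q$. So by Step 3, $I$ and $I'$ are graded by $\mu$. By (19), $I'$ is also graded by $\mu-w_0\nu$. It is therefore bigraded, and hence is an ideal of $A_0$.

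Lemma 2 with $c=b_{2\rho}$ shows that $I'$ is stable under all $\triangleleft E_i$ and $\triangleleft F_iK_i$. Hence $\Delta I'\subset A_0\otimes I'$, and some $x\in I'$ has counit $\varepsilon(x)\ne0$. Then $\varepsilon(x)1=S(x_{(1)})x_{(2)}\in I'$.

Thus some $b_\lambda$ lies in $I$. Replacing $\lambda$ by $\lambda+\tau\lambda$, we may assume $\lambda=\tau\lambda$. Then $b_\lambda=\pm c_\lambda^\dagger\circ c_\lambda$, so $\pi(c_\lambda)=0$. This contradicts (18).

### Step 6. The quantum group $\mathsf M$

Let $\mathsf M$ be the intersection of all Baaj–Vaes subalgebras of $\mathsf P$ with which every $\Pi(x)$ is affiliated. It is a Baaj–Vaes subalgebra, hence a locally compact quantum group. Assertions 1 and 2 now hold.

For $x\in\mathsf M$ we have $\Delta(\ell_cx)=(\ell_c\otimes\mathrm{id})\Delta x\in\mathsf P\bar\otimes\mathsf M$. The image of a coaction $\delta'$ consists exactly of the elements on which $\mathrm{id}\otimes\delta'$ and $\Delta\otimes\mathrm{id}$ agree [V, Thm. 2.7]. Applying this to $\Delta:\mathsf M\to\mathsf P\bar\otimes\mathsf M$ gives $\ell_cx\in\mathsf M$. This completes assertion 3.

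### Step 7. It is neither discrete nor compact

Suppose the quantum group is discrete. Then it has a normal counit $\varepsilon$. The normal characters $\varepsilon\circ\ell_t$ depend continuously on $t$ in the connected group $\mathbb T^\tau$, so they are all equal. Hence $\ell_t=(\varepsilon\ell_t\otimes\mathrm{id})\Delta=\mathrm{id}$. This contradicts assertion 3.

Suppose instead that it is compact, with Haar state $h_0$. We first show that $\pi$ is bounded. Let $V$ be irreducible, put $X_{rs}=\Pi((T_V)_{rs})$, and fix $r,s$. Let $F_j=1_{(j,\infty)}(|X_{rs}^*|)$. For $\eta'\in\mathcal K$,
$$o_j(\eta'):=\|(1\otimes\langle\eta'|)\Delta(F_j)\|\longrightarrow0.$$
Indeed, $\|(\mathrm{id}\otimes\varphi)\Delta(F_j)\|\le c\,h_0(F_j)\to0$ whenever $0\le\varphi\le c\,h_0$. Such $\varphi$ are norm dense in the positive normal functionals.

For $\zeta,\eta\in\mathcal D$, assertion 1 gives
$$\sum_l\langle\eta',X_{ls}\eta\rangle\,X_{rl}\zeta=(1\otimes\langle\eta'|)\,\Delta(X_{rs})(\zeta\otimes\eta).$$
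Insert $1=\Delta(1-F_j)+\Delta(F_j)$ on the right. The norm of this vector is then at most
$$j\|\eta\|\|\eta'\|\|\zeta\|+o_j(\eta')\sum_l\|X_{ls}\eta\|\,\|X_{rl}\zeta\|.$$
By faithfulness, finitely many of the vectors $(\langle\eta',X_{ls}\eta\rangle)_l$ span $\mathbb C^{\dim V}$. For large $j$ we obtain
$$\sum_l\|X_{rl}\zeta\|\le\mathrm{const}\cdot\|\zeta\|+\tfrac12\sum_l\|X_{rl}\zeta\|.$$
So $\pi$ is bounded, and $h_0\circ\Pi$ is a faithful invariant state on $\mathcal O$.

Now let $V$ be the quantum adjoint module and $T=T_V$. The matrix $H=(\mathrm{id}\otimes h_0\Pi)(T^\dagger T)$ is positive definite and satisfies $T^\dagger HT=H$. Since $T_{V^\tau}=sTs$, equation (1) gives $T^\dagger(s\epsilon)T=s\epsilon$. By Schur's lemma the unitary $s\epsilon$ is a multiple of $H$, so it is scalar. This forces $\tau=\mathrm{id}$ and $\epsilon=1$, which does not occur in the table. ∎
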